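\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\J}{\mathcal{J}_p}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\laps}{(-\Delta_p)^s}

\begin{document}

\title{An interval of eigenvalues and a continuum of decay rates for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
On a bounded open set, the Dirichlet eigenvalue problem
$$
\laps u=\lambda|u|^{p-2}u
$$
has a discrete spectrum if $p=2$. We prove that, for large $p$ and small $sp$, the spectrum can contain a whole interval in high dimensions, and a Cantor set in every dimension $n\geq2$. Consequently, the exponential decay rates of solutions of $|v_t|^{p-2}v_t+\laps v=0$ on a fixed bounded open set can fill an interval.
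\end{abstract}

\section{Introduction}
This paper concerns the eigenvalue problem
\begin{equation}\label{eig}
\begin{cases}
\laps u=\lambda|u|^{p-2}u&\text{in }\Omega,\\
u=0&\text{in }\R^n\setminus\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $0<s<1<p<\infty$, and
$$
\laps u(x)=2\,\text{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy.
$$
The \emph{spectrum} of $\Omega$ is the set of $\lambda$ for which \eqref{eig} has a nontrivial weak solution in $W_0^{s,p}(\Omega)$. Equivalently, it is the set of critical values of the Rayleigh quotient
\begin{equation}\label{ray}
\frac{\displaystyle\int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dxdy}{\displaystyle\int_\Omega|u|^p\,dx}.
\end{equation}
Our starting point is the doubly nonlinear evolution
\begin{equation}\label{flow}
|v_t|^{p-2}v_t+\laps v=0\quad\text{in }\Omega\times(0,\infty),\qquad v=0\quad\text{outside }\Omega.
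\end{equation}
Hynd and Lindgren \cite{HL16} showed that \eqref{ray} is monotone along this flow. They also showed that a solution, rescaled at the rate given by the first eigenvalue, tends either to a ground state or to zero. For $p=2$, the solutions with limit zero are sorted by a discrete sequence of faster rates. To decide whether such a picture survives for $p\neq2$, one has to understand the rest of the spectrum.

The bottom of the spectrum resembles the linear case. The first eigenvalue is simple and isolated, and the second is a mountain pass value. Moreover, the spectrum is closed and contains a divergent sequence of minimax values. See \cite{LL14}, \cite{FP14}, \cite{IS14} and \cite{BP16}. These works leave open whether the spectrum is discrete, whether it is countable, and even whether it has empty interior. The questions are inherited from the $p$-Laplacian; see \cite{Lin08} and the introduction of \cite{Bob26}.

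Our main result answers all three questions in the negative.

\begin{thm}\label{main}
Let $p\geq10^7$, $0<sp\leq10^{-7}$ and $n\geq100$. There is a bounded open set $\Omega\subset\R^n$ whose spectrum contains an interval of positive length. It is a countable union of balls with disjoint closures.
\end{thm}

In low dimensions the construction still yields uncountably many eigenvalues.

\begin{thm}\label{cantor}
Let $p$ and $s$ be as in Theorem \ref{main} and let $n\geq2$. There is a bounded open set $\Omega\subset\R^n$ whose spectrum contains a Cantor set.
\end{thm}

It follows that the large time behavior of \eqref{flow} admits no classification by countably many rates.

\begin{cor}\label{rates}
Let $\Omega$ be the set in Theorem \ref{main}. For every $\varrho$ in some interval of positive length, there is a weak solution $v$ of \eqref{flow} such that $e^{\varrho t}v(\cdot,t)$ has a nonzero limit in $W^{s,p}(\R^n)$ as $t\to\infty$.
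\end{cor}

The closest earlier results concern the local operator. Binding and Rynne \cite{BR08} produced any finite number of eigenvalues outside the minimax sequence, using a weight or a potential and periodic or Neumann conditions. Bobkov \cite{Bob26} recently found such an eigenvalue for the Dirichlet $p$-Laplacian on a rectangle. Brasco and Franzina \cite{BF19} obtained accumulation points on unions of balls, for the different problem in which the $L^p$ constraint is replaced by an $L^q$ constraint with $q<p$. In the opposite direction, countability of critical values is proved in \cite{FNSS} under strong structural assumptions, and Colbrook \cite{Col26} proved that the $p$-Laplacian of a finite graph has a finite spectrum. In Theorem \ref{main} there is no weight or potential, and all but finitely many points of the interval lie outside the minimax sequence.

The set $\Omega$ consists of $2n$ main balls of almost equal size and of infinitely many generations of much smaller balls. The problem reduces to finding critical points of a function of $n-1$ amplitudes $\theta$. In suitable coordinates $z=(z_0,z')$, a cloud of small balls with density $h$ changes this function by approximately
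$$
-\int h(z)\,|z_0+\theta\cdot z'|^{p/(p-1)}\,dz.
$$
This is a version of the cosine transform \cite{Kol05}. We use it, one scale at a time, to build a function with an interval of critical values, in the spirit of Whitney \cite{Whi35}. Realizing a prescribed reduced equation by varying the data of a PDE is an idea found, for instance, in \cite{PR95}. Successive corrections at finer scales go back to Nash \cite{Nas54}, and the replacement of a continuous medium by small balls is familiar from \cite{CM82}. The corrections we need are too numerous to be summed in absolute value. We gain a square root by choosing signs at random, as in \cite{SZ54}.

We have not optimized the numerical constants, but the proof does need large $p$ and small $sp$. Our sets are not connected, and we make no claim about smooth domains or about $s=1$.

The paper is organized as follows. Section \ref{sec:not} fixes notation. In Section \ref{sec:smooth} we show that the energy of a group of balls depends smoothly on the influence of the remaining ones. Section \ref{sec:red} contains the reduction to finitely many variables, and Section \ref{sec:flat} the iteration. The results above are proved in Section \ref{sec:end}.

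\section{Notation and prerequisites}\label{sec:not}
From now on $n\geq2$, and $p$ and $s$ are as in Theorem \ref{main}. We set
$$
d=n-1,\qquad\sigma=sp,\qquad p'=\frac p{p-1},\qquad m=2000,\qquad M=100m,
$$
so that $p\geq50M$ and $\sigma\leq1/(50M)$. Until Section \ref{sec:end}, the letter $t$ does not denote time.

Let $\J(t)=|t|^{p-2}t$ and $K(y)=|y|^{-n-\sigma}$. For an even kernel $0\leq j\leq K$, put
$$
[u]_j^p=\iint|u(x)-u(y)|^pj(x-y)\,dxdy,\qquad L_ju(x)=2p\int\J(u(x)-u(y))j(x-y)\,dy.
$$
We drop the subscript if $j=K$, so that $L=p\laps$. The space $W_0^{s,p}(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in the norm $[u]+\|u\|_p$. For a finite union of balls with disjoint closures, it contains every function of finite norm that vanishes outside these balls.

Let $I(t,t')=|t-t'|^p-|t|^p-|t'|^p$. Suppose $u=\sum u_i$, where the $u_i$ vanish outside disjoint sets $A_i$. Then
\begin{equation}\label{split}
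[u]^p=\sum_i\Big([u_i]^p+\frac12\int_{A_i}\Gamma_i(x,u_i)\,dx\Big),\qquad Lu=Lu_i+\partial_t\Gamma_i(x,u_i)\ \text{ in }A_i,
\end{equation}
where
$$
\Gamma_i(x,t)=2\sum_{l\neq i}\int_{A_l}I(t,u_l(y))K(x-y)\,dy.
$$
We call $\Gamma_i$ the \emph{exterior field} acting on $A_i$.

The first eigenvalue of the unit ball $B_1$ is denoted by $\lambda_1$. It has an eigenfunction $\varphi$ with $\|\varphi\|_p=1$ that is positive in $B_1$ and bounded (\cite{FP14}, \cite{BP16}), and continuous in $\R^n$ (Theorem 1.1 in \cite{IMS16}).

We use the Landau--Kolmogorov inequality in the following form. Let $f$ be defined on a ball of radius $r$ in a Banach space, with $|f|\leq\e$ and $r^k\|D^kf\|\leq B$, where $\e\leq B$. Then, on the concentric ball of radius $r/2$,
\begin{equation}\label{interp}
r^l\|D^lf\|\leq C(k)\,\e^{1-l/k}B^{l/k},\qquad0\leq l\leq k.
\end{equation}

Finally, a \emph{cluster} is a finite union $A$ of open unit balls with centers in $3\Z^n$. For $|e|\leq1/4$ and $A'=A-e$ we have
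\begin{equation}\label{cluster}
|A\triangle A'|\leq C|e||A|,\qquad\int_{\{y\notin A\cup A',\ |x-y|>1\}}K(x-y)\,dy\geq c\quad\text{for all }x.
\end{equation}
Constants $c,C>0$ may depend on $n,p,s$, but never on the cluster.

\section{Smooth dependence on the exterior field}\label{sec:smooth}
In this section we prove that the energy of a cluster is a smooth function of the exterior field. We truncate the kernel at distance $\e$. The truncated problem is smooth, with bounds that grow like small powers of $1/\e$, while the truncation error is almost of order $\e$. The error estimate rests on the $L^1$ contraction property of nonlocal diffusions, see \cite{AMRT}. We write $L_j^\e$ for the operator with kernel $j1_{\{|y|>\e\}}$.

\begin{lem}\label{lem:smooth}
Let $A$ be a cluster, $0\leq j\leq K$ an even kernel, $T,\Lambda\geq1$ and $0<\delta\leq1$. Let $\omega\mapsto\Gamma_\omega\in C^{5M}(\overline A\times[-T,T])$ be affine on the unit ball of a Banach space, with $\|\Gamma_\omega\|\leq\Lambda$. Suppose that $f=\partial_t\Gamma_\omega$ satisfies
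\begin{equation}\label{barrier}
L_j^1(T1_A)\pm f(\cdot,\pm T)\geq1\quad\text{in }A
\end{equation}
for all $\omega$, and that one of the following holds for all $\omega$:
\begin{itemize}
\item[(a)] $\partial_tf\geq\delta$;
\item[(b)] $j\geq K/2$, $\partial_tf\geq0$, $f(\cdot,0)=-1$ and $\delta=1$.
\end{itemize}
Then the problem
$$
\E(\omega)=\frac1{|A|}\min\Big\{[w]_j^p+\int_A\Gamma_\omega(x,w)\,dx:\ |w|\leq T1_A\Big\}
$$
has a unique minimizer $w$. It solves $L_jw+f(x,w)=0$ in $A$ and satisfies $\|w(\cdot+e)-w\|_1=O(|e|^{1/2})$. For $\|\omega\|<1/2$,
$$
D\E(\omega)=\frac1{|A|}\int_A(D_\omega\Gamma_\omega)(x,w)\,dx,\qquad\|\E\|_{C^{2M}}\leq C(T,\Lambda)\,\delta^{-5M}.
$$
In case (a), the map $\omega\mapsto w\in L^\infty$ is Lipschitz.
\end{lem}

\begin{proof}
\noindent{\bf Step 1: The truncated problem.}
Let $\e\leq1/4$ be dyadic and let $Q=\delta^{-1}\e^{-2\sigma}$. The truncated kernel has integral at most $C\e^{-\sigma}$. Hence $P(w)=L_j^\e w+f(x,w)$, viewed as a map of $(\omega,w)$ into $L^\infty(A)$, has $C^{4M}$ norm at most $C\e^{-\sigma}$.

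Put $t_\e=-T$ in case (a), and $t_\e=c\e^{\sigma/(p-1)}$ with $c$ small in case (b). Then $P(t_\e1_A)\leq-1/2$ and $P(T1_A)\geq1$. If $t_\e\leq w\leq T$ in $A$, then
$$
DP(w)\eta(x)=\int_Ak_w(x,y)(\eta(x)-\eta(y))\,dy+c_w(x)\eta(x),\qquad k_w\geq0,\quad c_w\geq c\delta\e^\sigma.
$$
In case (b), the bound on $c_w$ comes from the points $y\notin A$, by \eqref{cluster}. For small $\vartheta>0$, the map $w\mapsto w-\vartheta P(w)$ is therefore an order preserving contraction of this order interval into its interior. Let $w_\e$ be its fixed point, and let $\E_\e$ be the truncated energy of $w_\e$ divided by $|A|$.

The inverse of $DP$ has norm at most $C\delta^{-1}\e^{-\sigma}$. Implicit differentiation and induction give $\|D^l_\omega w_\e\|_\infty\leq CQ^{2l-1}$ for $1\leq l\leq4M$. In case (a) we have $c_w\geq\delta$, so also $\|D_\omega w_\e\|_\infty\leq C/\delta$. It follows that
\begin{equation}\label{Eeps}
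D\E_\e=\frac1{|A|}\int_A(D_\omega\Gamma_\omega)(x,w_\e)\,dx,\qquad\|D^l\E_\e\|\leq CQ^{2l}\quad(1\leq l\leq4M).
\end{equation}

\noindent{\bf Step 2: Estimates in $L^1$.}
Let $A'=A-e$ with $|e|\leq1/4$. Let $w$ and $w'$ vanish outside $A$ and $A'$, respectively, and take values in $[t_\e,T]$ there. Multiply $L_j^\e w-L_j^\e w'$ by $\operatorname{sgn}(w-w')$, integrate, and symmetrize in $x$ and $y$. The resulting integrand is nonnegative. Keeping only the pairs $x\in A\cap A'$, $y\notin A\cup A'$, we find
$$
c\delta\e^\sigma\|w-w'\|_1\leq\int_{A\cap A'}\big|L_j^\e w+f(x,w)-L_j^\e w'-f(x,w')\big|\,dx+C\e^{-\sigma}|A\triangle A'|.
$$
With $w=w_\e$ and $w'=w_\e(\cdot+e)$, this gives
\begin{equation}\label{BV}
\|w_\e(\cdot+e)-w_\e\|_1\leq CQ|e||A|.
\end{equation}
Hence $\|(L_j^{\e/2}-L_j^\e)w_\e\|_1\leq CQ\e^{1-\sigma}|A|$. We apply the inequality again, at level $\e/2$ and with $e=0$, to obtain
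\begin{equation}\label{cauchy}
\|w_{\e/2}-w_\e\|_1\leq CQ^2\e|A|.
\end{equation}
Together, \eqref{BV} and \eqref{cauchy} give $|\E_{\e/2}-\E_\e|\leq CQ^3\e$.

\noindent{\bf Step 3: Passing to the limit.}
By \eqref{cauchy}, $w_\e$ converges in $L^1$ to some $w$ at the rate $\e^{1-4\sigma}$. With \eqref{BV}, this yields the translation estimate for $w$. Thus $L_jw$ converges absolutely in $L^1$, and both the equation and the energy pass to the limit. By strict convexity, $w$ is the unique minimizer. Finally, \eqref{interp} and \eqref{Eeps} give
$$
\|\E_{\e/2}-\E_\e\|_{C^{2M}}\leq C\e^{1/2}Q^{4M+3}\leq C\e^{1/4}\delta^{-5M},
$$
which is summable over dyadic $\e$.
\end{proof}

The next lemma describes a cluster on which the solution has small amplitude $\tau$. Let $\mathcal V_\Lambda$ be the set of $\gamma\in C^{5M}([-1,1])$ with $\gamma(0)=0$, $\gamma''(0)\geq1/\Lambda$ and $\|\gamma\|\leq\Lambda$.

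\begin{lem}\label{lem:law}
For each cluster $A$ there is $c_A\in[c,C]$ with the following property. Given $\Lambda\geq1$, let $T_1$ be large and then let $\tau$ be small, independently of $A$. Then
$$
g(\gamma)=-\frac1{c_A|A|}\min\Big\{[w]^p+\int_A\tau^{-1}\gamma(\tau w)\,dx:\ |w|\leq T_11_A\Big\}
$$
satisfies the following on $\mathcal V_\Lambda$, with $C$ independent of $A$ and $\tau$:
\begin{itemize}
\item[(i)] $\|g\|_{C^{2M}}\leq C\tau^{-5M}$;
\item[(ii)] the restriction of $g$ to any hyperplane $\{\gamma'(0)=\mathrm{const}\}$ has $C^{2M}$ norm at most $C$;
\item[(iii)] $\big|g(\gamma)-|\gamma'(0)|^{p'}\big|\leq C\tau$.
\end{itemize}
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:smooth} on the ball of radius $1/(2\Lambda)$ about $\gamma$. Condition \eqref{barrier} holds for large $T_1$ by \eqref{cluster}. Case (a) with $\delta=c\tau$ gives (i).

For (ii), fix $N=-\gamma'(0)$. If $N=0$, then $g=0$. By symmetry we may assume $N>0$. Define $b>0$ by $b^{p-1}+\tau b=N$, and put $\alpha=b^{p-1}/N$. The substitution $w=bW$ turns the functional into
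$$
bN\Big(\alpha[W]^p+\int_A\big((1-\alpha)\tilde\gamma(W)-W\big)dx\Big),\qquad\tilde\gamma(t)=\frac{\gamma(\tau bt)-\gamma'(0)\tau bt}{(\tau b)^2}.
$$
Here $b$ and $N$ are bounded, $\gamma\mapsto\tilde\gamma$ is linear and uniformly bounded, and $\tilde\gamma''\geq c$. Condition \eqref{barrier} holds for some $T=T(\Lambda)$, and we take $T_1\geq bT$. Case (a) applies with $\delta=c$ if $\alpha\leq1/2$, and case (b) applies otherwise. The resulting solution is also the minimizer in the definition of $g$, by convexity. This proves (ii).

By homogeneity, the unconstrained minimum of $[w]^p-N\int_Aw$ over $W_0^{s,p}(A)$ has the form $-c_A|A||N|^{p'}$. This defines $c_A$. Its bounds follow from $[w]^p\geq c\|w\|_p^p$ and $[1_A]^p\leq C|A|$. Case (b) shows that the minimizer satisfies $|w|\leq T_1$. Now (iii) follows from $|\tau^{-1}\gamma(\tau t)+Nt|\leq C\tau$ for $|t|\leq T_1$.
\end{proof}

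We turn to a ball that carries a perturbed ground state. Fix $T=2\max\varphi+1$ from now on.

\begin{lem}\label{lem:ball}
For $a$ near $1$ and $\gamma$ near $0$ in $C^{5M}(\overline B_1\times[-T,T])$, there are $w\in W_0^{s,p}(B_1)$ and $\ell\in\R$ with
$$
Lw+\partial_t\gamma(x,w)=p\ell\,\J(w)\ \text{ in }B_1,\qquad\|w\|_p^p=a,\qquad|w|\leq T,
$$
and $w=a^{1/p}\varphi$ if $\gamma=0$. The function $\M(a,\gamma)=[w]^p+\int_{B_1}\gamma(x,w)\,dx$ has bounded derivatives up to order $M+1$, and
\begin{equation}\label{envM}
\partial_a\M=\ell,\qquad D_\gamma\M[\dot\gamma]=\int_{B_1}\dot\gamma(x,w)\,dx.
\end{equation}
\end{lem}

\begin{proof}
Write $\Delta u=u(x)-u(y)$ and $K_\varphi(x,y)=|\Delta\varphi|^{p-2}K(x-y)$.

\noindent{\bf Step 1: A pointwise inequality.}
We claim that
\begin{equation}\label{diag}
2\int K_\varphi(x_0,y)\,dy>\lambda_1\varphi(x_0)^{p-2}\qquad\text{for every }x_0\in\overline B_1.
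\end{equation}
We may assume that $x_0\in B_1$ and that the integral is finite. Then $v=\varphi-\varphi(x_0)$ satisfies $r^{-n-\sigma}\int_{B_{2r}(x_0)}|v|^{p-1}\to0$ as $r\to0$.

Test the equation for $\varphi$ with a mollifier supported in $B_r(x_0)$. Since $\sigma<1$, the pairs with both points in $B_{2r}(x_0)$ contribute at most $Cr^{-n-\sigma}\int_{B_{2r}(x_0)}|v|^{p-1}$. For $x\in B_r(x_0)$ and $y\notin B_{2r}(x_0)$, we use $K(x-y)\leq CK(x_0-y)$ and
$$
|\J(v(x)-v(y))+\J(v(y))|\leq C|v(x)|^{p-1}+C|v(x)||v(y)|^{p-2}.
$$
Letting $r\to0$ shows that the equation holds pointwise at $x_0$. It can be written as
$$
\varphi(x_0)\Big(2\int K_\varphi(x_0,y)\,dy-\lambda_1\varphi(x_0)^{p-2}\Big)=2\int K_\varphi(x_0,y)\varphi(y)\,dy,
$$
and the right side is positive. This proves \eqref{diag}.

\noindent{\bf Step 2: A Fredholm equation.}
By monotone convergence and compactness, \eqref{diag} remains true when $K$ is replaced by some smooth even kernel $0\leq K_1\leq K$ that equals $K$ outside a small ball. Put $j=K-K_1$ and
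$$
U_w(x,t)=2\int_{\R^n}|t-w(y)|^pK_1(x-y)\,dy,
$$
so that $Lw=L_jw+\partial_tU_w(x,w)$. The function $U_\varphi-\lambda_1|t|^p$ has positive second $t$-derivative near the graph of $\varphi$. Modify it away from the graph to obtain $\Sigma_0\in C^{5M}$ with $\partial_t^2\Sigma_0\geq c$ and $\pm\partial_t\Sigma_0(\cdot,\pm T)\geq2$.

For small $\Sigma$, apply Lemma \ref{lem:smooth}(a) to $\Sigma_0+\Sigma$, and call the minimizer $w(\Sigma)$. Then $w(0)=\varphi$ and $\|w(\Sigma)-\varphi\|_\infty\leq C\|\Sigma\|$. The translation estimate for $\varphi$ gives $K_\varphi\in L^1(\R^{2n})$. It suffices to solve
\begin{equation}\label{fred}
\Sigma-(U_{w(\Sigma)}-U_\varphi)+(\ell-\lambda_1)|t|^p=\gamma,\qquad\|w(\Sigma)\|_p^p=a
\end{equation}
for $(\Sigma,\ell)$. Both $U_{w(\Sigma)}\in C^{5M+1}$ and $\|w(\Sigma)\|_p^p$ are continuous affine functions of $D\E(\Sigma)$. Hence the left side of \eqref{fred} is a $C^{2M-1}$ map, and its derivative at $(0,\lambda_1)$ is a compact perturbation of the identity.

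\noindent{\bf Step 3: Injectivity of the derivative.}
Let $(\dot\Sigma,\dot\ell)$ be in the kernel. Let $\eta$ be a weak-$*$ limit point in $L^\infty$ of $(w(\e\dot\Sigma)-\varphi)/\e$ as $\e\to0$. Then $\int\varphi^{p-1}\eta=0$ and
$$
\iint K_\varphi\,\Delta\eta\,\Delta\zeta=\int\Big(\lambda_1\varphi^{p-2}\eta+\frac{\dot\ell}{p-1}\varphi^{p-1}\Big)\zeta
$$
for $\zeta\in C_c^\infty(B_1)$. As $K_\varphi$ is integrable, this identity and the equation for $\varphi$ extend to all bounded $\zeta$ that vanish outside $B_1$. The choice $\zeta=\varphi$ gives $\dot\ell=0$.

Next take $\zeta=\eta$, and test the equation for $\varphi$ with $\eta^2/(\varphi+\e)$, as in Picone's inequality \cite{BF14}. Subtracting, we get
$$
\iint K_\varphi\,(\varphi(x)+\e)(\varphi(y)+\e)\Big(\Delta\frac\eta{\varphi+\e}\Big)^2=\lambda_1\int\frac{\e\,\varphi^{p-2}\eta^2}{\varphi+\e}\longrightarrow0.
$$
Thus $\eta/\varphi$ takes the same value at almost every pair of points of $B_1$ with $\Delta\varphi\neq0$. Since $\varphi$ is not constant, $\eta/\varphi$ is constant. Hence $\eta=0$, and then $\dot\Sigma=0$.

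The inverse function theorem now solves \eqref{fred}. By uniqueness, $w=a^{1/p}\varphi$ if $\gamma=0$. The solution is a Lipschitz function of $(a,\gamma)$ in $L^\infty$. For two solutions $w$ and $\tilde w$, convexity gives
$$
\int Lw\,(\tilde w-w)\leq[\tilde w]^p-[w]^p\leq\int L\tilde w\,(\tilde w-w).
$$
Inserting the equations yields \eqref{envM}. The right sides of \eqref{envM} are $\ell$ and $|B_1|D\E(\Sigma)[\dot\gamma]$, which are of class $C^{2M-1}$.
\end{proof}

\section{Reduction to finitely many variables}\label{sec:red}
In this section we fix the regions in which the balls will lie and assign an energy to each region. Coupling these energies through their fields leads to a function of finitely many variables. Lemma \ref{lem:eig} relates its critical points to eigenvalues.

We begin with the geometry. For small $\theta\in\R^d$, set $a_0=1$ and $a_i=(1+\theta_i)^{p'}$ for $1\leq i\leq d$. Given linearly independent points $x_0,\dots,x_d\in\R^n$, define
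$$
\Pi(\theta)=\sum K(\epsilon x_i-\epsilon'x_l)\int_{B_1}\int_{B_1}I\big(\epsilon a_i^{1/p}\varphi(x),\epsilon'a_l^{1/p}\varphi(y)\big)\,dxdy.
$$
The sum runs over ordered pairs of distinct elements $(\epsilon,i)$, $(\epsilon',l)$ of $\{\pm1\}\times\{0,\dots,d\}$. For $\epsilon=\epsilon'$, the Hessian of the double integral with respect to $(a_i,a_l)$ at $(1,1)$ is
$$
\frac{p-1}p\,(\dot a_i-\dot a_l)^2\int_{B_1}\int_{B_1}|\varphi(x)-\varphi(y)|^{p-2}\varphi(x)\varphi(y)\,dxdy.
$$
We fix the $x_i$ so close to one unit vector that these terms dominate. Then the Hessian of $\Pi$ with respect to $(a_1,\dots,a_d)$ is positive definite at $\theta=0$.

The functions
$$
Z_i(x)=2p\big(K(x-x_i)-K(x+x_i)\big)\int_{B_1}\varphi^{p-1}
$$
are odd, and $\nabla Z_i(0)$ is a nonzero multiple of $x_i$. Hence $z_0=Z_0+\dots+Z_d$ and $z'=(Z_1,\dots,Z_d)$ are smooth odd coordinates near the origin. We identify $x$ with $z=(z_0,z')$ there. For a small fixed $\e_0\leq1/4$ and $k\geq0$, let
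$$
S_k=\Big\{|z_0|\leq\e_0,\ \frac12\leq\frac{4^k|z'|}{\e_0}\leq1\Big\},\qquad S_k'=\Big\{|z_0|\leq\frac{\e_0}2,\ 0.6\leq\frac{4^k|z'|}{\e_0}\leq0.9\Big\}.
$$

For $q=(\theta,\mu)\in\R^d\times\R$, $\mathbf c=(c_0,\dots,c_d)$ and even $0\leq h_0\in C_c^\infty(\operatorname{int}S_0)$, put
$$
F^0(q)=2\sum_{i=0}^d(c_i-\mu)a_i+\Pi(\theta)-\int h_0(z)|z_0+\theta\cdot z'|^{p'}dz.
$$
This smooth function will be the leading part of the reduced energy. By the \emph{jet} of a function of $q$ we mean the list of its derivatives $\partial_\theta^\beta$ with $|\beta|<m$.

\begin{lem}\label{lem:simplex}
There is a finite-dimensional simplex of data $(\mathbf c,h_0)$ that is mapped affinely and bijectively onto a neighborhood of zero by taking the jet of $F^0$ at $q=0$.
\end{lem}

\begin{proof}
The jets obtained from all data form a convex set, and it suffices to show that zero is an interior point. If it is not, there is a nonzero functional $P=\sum P_\beta\partial_\theta^\beta|_{q=0}$ with $PF^0\leq0$ for all data. Then $Pa_i=0$ for all $i$, and $P\Pi\leq0$. Moreover, the even distribution
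$$
P|z_0+\theta\cdot z'|^{p'}=\sum_\beta P_\beta\,(z')^\beta\,\partial_{z_0}^{|\beta|}|z_0|^{p'}
$$
is nonnegative in the interior of $S_0$, so it is a locally finite measure there.

Let $l$ be the order of $P$. For $z'$ in some open set, the density is comparable to $|z_0|^{p'-l}$ as $z_0\to0$. Since $1<p'<2$, this forces $l\leq2$. As $P$ annihilates affine functions of $(a_1,\dots,a_d)$, it has the form $\sum P_{ik}\partial_{a_i}\partial_{a_k}$. Letting $z_0\to0$ shows that the nonzero matrix $(P_{ik})$ is positive semidefinite, because $z'$ takes all directions. Hence $P\Pi>0$, a contradiction.
\end{proof}

From now on the data lie in this simplex, and all constants are uniform over it.

The \emph{regions} are the sets $S_k$ and $2n$ small fixed closed balls centered at the points $\pm x_i$. They are pairwise disjoint. A \emph{field} is a function $\Gamma(x,t)$, defined for $x$ in the regions and $|t|\leq T$, such that $\Gamma(x,0)=0$ and
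$$
\|\Gamma\|=\sup_S\|\Gamma\|_{C^{7M}(S\times[-T,T])}<\infty.
$$
We write $N=-\partial_t\Gamma(\cdot,0)$. A \emph{system} is a family of real functions $G_S(q,\Gamma)$, one for each region, where $G_S$ depends on $\Gamma$ only through $\Gamma|_S$. It generates the field
\begin{equation}\label{Phi}
\Phi(q,\Gamma)(x,t)=2\sum_{S\not\ni x}D_\Gamma G_S(q,\Gamma)\big[I(t,\cdot)K(x-\cdot)\big].
\end{equation}
The distance from $S_k$ to the other regions is at least $c4^{-k}$, and $I\in C^{20M}$. Therefore the term of \eqref{Phi} coming from $S_k$ has norm at most $C_k\|D_\Gamma G_{S_k}\|$. Here and below, $C_k$ denotes a constant of the form $C^{k+1}$. If $\Gamma(q)$ solves $\Gamma=\Phi(q,\Gamma)$, the \emph{reduced energy} is
\begin{equation}\label{F}
F(q)=\sum_S\Big(G_S(q,\Gamma)-\frac12D_\Gamma G_S(q,\Gamma)[\Gamma]\Big)\Big|_{\Gamma=\Gamma(q)}.
\end{equation}
This definition imitates \eqref{split}.

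The \emph{limit system} assigns the functions
\begin{equation}\label{limsys}
(c_i-\mu)a_i+\int_{B_1}\Gamma(\pm x_i,\pm a_i^{1/p}\varphi(y))\,dy,\qquad-\int h_0|N|^{p'}dz,\qquad0
\end{equation}
to the region about $\pm x_i$, to $S_0$, and to $S_k$ with $k\geq1$, respectively. Its map $\Phi^0$ depends on $\Gamma$ only through $\Gamma|_{S_0}$, while $\Phi^0|_{S_0}$ does not depend on $\Gamma$. So it has a unique fixed point $\Gamma^0_\theta$, which is independent of $\mu$. A direct computation shows that its reduced energy is $F^0$, and that
\begin{equation}\label{N0}
N^0_\theta=z_0+\theta\cdot z',\qquad\partial_t^2\Gamma_\theta^0(\cdot,0)\geq c\qquad\text{on every }S_k.
\end{equation}
The term from $S_0$ does not affect \eqref{N0}, since it is a multiple of $\J(t)$.

Fix a small $\e_1$ such that all fields within distance $4\e_1$ of $\Gamma_0^0$ satisfy $\partial_{z_0}N\geq1/2$ and $\Gamma(z,\cdot)\in\mathcal V_\Lambda$ on every $S_k$, for a fixed $\Lambda$. Norms of functions of $(q,\Gamma)$ refer to the set $|q|,\|\Gamma-\Gamma_0^0\|\leq\e_1$. This leaves room for \eqref{interp}.

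We now introduce a small parameter $\kappa>0$ and the scales
$$
\rho_k=\kappa^{(5/4)^k}.
$$
Constants do not depend on $\kappa$ or $k$, and $o(1)$ refers to $\kappa\to0$, uniformly in $k$. We often use that $\sum_kC_k\rho_k^\e=o(1)$ for each fixed $\e>0$. Define $R$, $R_i$ and $\lambda=\lambda(\mu)$ by
$$
R^n=\kappa,\qquad\lambda_1R_i^{-\sigma}=\lambda_1R^{-\sigma}+\kappa c_i,\qquad\lambda(\mu)=\lambda_1R^{-\sigma}+\kappa\mu.
$$
The energy of a function $u$ living in one region will be
\begin{equation}\label{energy}
\kappa^{-2}\Big([u]^p-\lambda\|u\|_p^p+\kappa\int\Gamma(x,u)\,dx\Big).
\end{equation}

The \emph{main balls} are $B_{R_i}(\pm x_i)$. Let $\gamma_i(y,t)=\Gamma(x_i+R_iy,t)$. On $B_{R_i}(x_i)$ we take $u(x_i+R_iy)=w(y)$, where $w$ comes from Lemma \ref{lem:ball} with data $(a_i,\kappa R_i^\sigma\gamma_i)$. Then \eqref{energy} equals
\begin{equation}\label{Gmain}
\Big(\frac{R_i}R\Big)^n\Big((c_i-\mu)a_i+\int_0^1D_\gamma\M(a_i,\vartheta\kappa R_i^\sigma\gamma_i)[\gamma_i]\,d\vartheta\Big).
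\end{equation}
The ball about $-x_i$ is treated by the reflection $(x,t)\mapsto(-x,-t)$. The functions \eqref{Gmain} are bounded in $C^M$. They converge uniformly to the first function in \eqref{limsys} as $\kappa\to0$.

For the small balls, let $C_*$ be a large fixed constant and put
$$
\tau_0=C_*\kappa,\qquad\tau_k=C_*\kappa\rho_k^4\quad(k\geq1),\qquad r_k^\sigma=\tau_k^{p-1}/\kappa.
$$
Note that $r_k^{1/4}\leq\tau_k^p$. Choose an odd integer $n_k$ comparable to $r_k^{-1/2}$. Let $A_k$ be the cluster of $n_k^n$ balls in the cube of side $3n_k$ centered at the origin. Let $g_k$ be the function of Lemma \ref{lem:law} for $A_k$ and $\tau_k$. The \emph{averaged energy} of a density $h$ supported in the interior of $S_k$ is
$$
\Gb_k[h](\Gamma)=-\int h(z)\,g_k(\Gamma(z,\cdot))\,dz.
$$
It is much smoother than $g_k$.

\begin{lem}\label{lem:avg}
For $l\leq M$ we have $\|D^l\Gb_k[h]\|\leq C\|h\|_{C^l}$.
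\end{lem}

\begin{proof}
Consider a line $\Gamma_\vartheta=\Gamma+\vartheta\dot\Gamma$ with $\|\dot\Gamma\|=1$. Put $b=\dot N/\partial_{z_0}N_\vartheta$ and $Y=\partial_\vartheta-b\,\partial_{z_0}$. Since $N_\vartheta(z)$ is constant along the flow of $Y$, Lemma \ref{lem:law}(ii) shows that $Y^lg_k(\Gamma_\vartheta(z,\cdot))$ is bounded. Now apply the identity
$$
\frac d{d\vartheta}\int Hg\,dz=\int\Big(H\,Yg+\big(\partial_\vartheta H-\partial_{z_0}(bH)\big)g\Big)dz
$$
$l$ times, and polarize.
\end{proof}

Let $\Omega_k\subset S_k$ be a set such that $\Omega_k/r_k$ is a cluster. We define $G[\Omega_k](q,\Gamma)$ as the minimum of \eqref{energy} over $|u|\leq T_1\tau_k1_{\Omega_k}$. The following lemma replaces a density by balls.

\begin{lem}\label{lem:real}
Let $k=0$ and $h=h_0$. Alternatively, let $k\geq1$ and let $h$ be even, with $0\leq h\leq2\rho_k^4$ and with support in $S_k$ at distance at least $c4^{-k}$ from $\partial S_k$. Then there is $\Omega_k=-\Omega_k$ such that
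$$
\|G[\Omega_k]-\Gb_k[h]\|_{C^M}\leq\tau_k^M.
$$
The minimizer satisfies $Lu+\kappa\partial_t\Gamma(x,u)=p\lambda\J(u)$ in $\Omega_k$, and $[u]^p\leq C\tau_k$.
\end{lem}

\begin{proof}
Write $\tau=\tau_k$ and $r=r_k$. The substitution $u(ry)=\tau w(y)$ turns $G[\Omega_k]$ into $\kappa^{-1}\tau|\Omega_k|\,\E$. Here $\E$ is the quantity in Lemma \ref{lem:smooth} for the cluster $\Omega_k/r$, the kernel $K$ and the function
\begin{equation}\label{scaled}
\tau^{-1}\Gamma(ry,\tau t)-\lambda\kappa^{-1}\tau^{p-1}|t|^p.
\end{equation}
The coefficient of $|t|^p$ is $O(\tau^{p-3})$, so case (a) applies with $\delta=c\tau$. This gives the assertions about $u$. With Lemma \ref{lem:law}(i), it also shows that both energies have $C^{2M}$ norm at most $C\tau^{-5M}$.

To choose $\Omega_k$, tile $\R^n$ by cubes of side $3n_kr$, called blocks, with one block centered at the origin. Group the blocks symmetrically into larger cubes of side comparable to $r^{1/4}$. In each larger cube $D$, select blocks whose total volume is within one block of
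$$
\frac{3^n\kappa}{|B_1|c_{A_k}\tau}\int_Dh\,dz.
$$
This is possible if $C_*$ is large, and we can do it symmetrically. Fill each selected block with a translate of $rA_k$, and let $\Omega_k$ be the union.

We compare $\E$ with the average of the minima for the separate blocks. By \eqref{split} and $\sigma<1$, discarding the interaction between blocks changes $\E$ by at most $Cn_k^{-\sigma}\leq C\tau^{(p-2)/2}$. Discarding the last term in \eqref{scaled} costs $C\tau^{p-3}$. Freezing the first argument of $\Gamma$ in each block costs $Cr^{1/2}$. What remains is a Riemann sum for $\Gb_k[h]$. Its error is at most $Cr^{1/4}$, because $z\mapsto g_k(\Gamma(z,\cdot))$ is uniformly Lipschitz.

Thus the two energies differ by at most $C\tau^{(p-2)/2}$. By \eqref{interp}, their difference has $C^M$ norm at most $C\tau^{(p-2)/4-5M/2}\leq\tau^M$.
\end{proof}

Only nonnegative densities can be realized. To allow corrections of either sign, we give every region a background density from the start. For $k\geq1$, let $\bar h_k=\rho_k^4\zeta_k$. Here $0\leq\zeta_k\leq1$ is an even cutoff function that equals $1$ on $S_k'$, is supported as in Lemma \ref{lem:real}, and has $\|\zeta_k\|_{C^M}\leq C_k$.

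\begin{defn}
A system is \emph{admissible} if it is invariant under $(x,t)\mapsto(-x,-t)$, is given by \eqref{Gmain} on the main regions, and satisfies
$$
\|G_{S_0}-\Gb_0[h_0]\|_{C^M}\leq\kappa,\qquad\|D^lG_{S_i}\|\leq\rho_i^{7/2-l}\quad(i\geq1,\ 0\leq l\leq M).
$$
It has \emph{depth} $k$ if, in addition, $G_{S_i}=\Gb_i[\bar h_i]$ for all $i>k$.
\end{defn}

\begin{prop}\label{prop:red}
For small $\kappa$, and for $q$ in a fixed small ball, every admissible system has a unique fixed point $\Gamma(q)$ in a fixed neighborhood of $\Gamma^0_0$. It satisfies $\Gamma(q)(-x,-t)=\Gamma(q)(x,t)$, and the following hold.
\begin{itemize}
\item[(i)] $\Gamma(q)-\Gamma_\theta^0=o(1)$ in $C^2$ with respect to $q$. For depth $0$, also $F-F^0=o(1)$ in $C^m$.
\item[(ii)] For depth $k$, $\|D_q^l\Gamma\|+|D_q^lF|\leq C\rho_k^{1-l}$ whenever $1\leq l<M$.
\item[(iii)] If two admissible systems differ only on regions $S_i$ with $i\geq k\geq1$, their fixed points differ by at most $\rho_k^2$.
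\item[(iv)] If $\partial$ denotes differentiation with respect to $q$, or to a further parameter of the system, then $\partial F=\sum_S(\partial G_S)(q,\Gamma(q))$.
\end{itemize}
\end{prop}

\begin{proof}
The energies of the main regions and of $S_0$ are bounded in $C^M$. They converge uniformly to those in \eqref{limsys}, where for $S_0$ we use Lemma \ref{lem:law}(iii). By \eqref{interp}, they converge in $C^{M-1}$. The other regions contribute at most $\sum C_i\rho_i^{1/2}$ to the $C^2$ norm of $\Phi$. Hence $\Phi-\Phi^0=o(1)$ in $C^2$. For depth $0$, Lemma \ref{lem:avg} gives the same in $C^{M-2}$.

By its triangular structure, $\Phi^0$ has Lipschitz constant at most $1/4$ in the norm $\max(C\|\Gamma|_{S_0}\|,\|\Gamma\|)$ if $C$ is large. So $\Phi$ is a contraction of a small ball in this norm. This gives the fixed point, its symmetry, (i) and (iii).

For depth $k$ and $1\leq l<M$, Lemma \ref{lem:avg} gives
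$$
\|D^l\Phi\|\leq C+\sum_{1\leq i\leq k}C_i\rho_i^{5/2-l}+\sum_{i>k}C_i\rho_i^4\leq C\rho_k^{1-l}.
$$
The sum in \eqref{F} obeys the same bound. Bounds of this form are preserved by composition and by implicit differentiation, which proves (ii).

For (iv), let $\mathsf m=\sum_SD_\Gamma G_S(q,\Gamma(q))$. Differentiating \eqref{F} gives the asserted term plus $\frac12(\mathsf m[\partial\Gamma]-(\partial\mathsf m)[\Gamma])$. This difference vanishes because the kernel $I(t,t')K(x-y)$ in \eqref{Phi} is symmetric.
\end{proof}

\begin{lem}\label{lem:eig}
Suppose that an admissible system has $G_{S_k}=G[\Omega_k]$ for all $k\geq0$. Let $\Omega$ be the union of the main balls and the sets $\Omega_k$. If $F(q)=0$ and $\nabla_\theta F(q)=0$, then $\lambda(\mu)$ belongs to the spectrum of $\Omega$.
\end{lem}

\begin{proof}
Let $u_S$ be the functions that define the energies $G_S(q,\Gamma(q))$. By Lemma \ref{lem:real}, $u=\sum u_S$ converges in $W_0^{s,p}(\Omega)$, and it is nonzero. By Lemmas \ref{lem:smooth} and \ref{lem:ball},
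$$
D_\Gamma G_S[\dot\Gamma]=\kappa^{-1}\int_S\dot\Gamma(x,u_S)\,dx.
$$
The fixed point equation therefore says that $\kappa\Gamma(q)$ is the exterior field in \eqref{split}. Consequently,
$$
\kappa^2F(q)=[u]^p-\lambda\|u\|_p^p,
$$
and $Lu=p\lambda\J(u)$ in every $\Omega_k$. In $B_{R_i}(\pm x_i)$ we have $Lu=p(\lambda+e_i)\J(u)$ for a constant $e_i$, which is the same for both signs by symmetry.

By \eqref{envM}, the derivative of \eqref{Gmain} with respect to $a_i$ is $\kappa^{-2}R_i^ne_i$. So Proposition \ref{prop:red}(iv) and $\nabla_\theta F=0$ give $e_1=\dots=e_d=0$. Testing the equation with $u$ now yields $2R_0^ne_0=\kappa^2F(q)=0$.
\end{proof}

\section{Flat points of the reduced energy}\label{sec:flat}
In this section we choose the sets $\Omega_k$ so that the reduced energy is almost flat in $\theta$ at every node of a tree of points.

For each $k\geq1$, fix a nonempty list of at most $2\rho_k^{-8}$ pairs $(v_j,\nu_j)\in\R^d\times\R$ with
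\begin{equation}\label{list}
|v_j|\leq\rho_k^{0.85},\qquad|v_i-v_j|\geq\rho_k^{0.95}\ \ (i\neq j),\qquad|\nu_j|\leq\rho_k^{32}-\rho_k^{40}.
\end{equation}
The only node of level $0$ is $q=0$. Each node $P=(\theta,\mu)$ of level $k-1$ will receive a sign $\epsilon_P$. Its children, of level $k$, are the points $(\theta+v_j,\mu+\epsilon_P\nu_j)$. To a node $(\theta,\mu)$ of level $k$ we attach the interval $[\mu-\rho_k^{40},\mu+\rho_k^{40}]$. Since $\rho_{k-1}^{40}=\rho_k^{32}$, these intervals are nested along each branch. There are at most $2^k\rho_k^{-40}$ nodes of level $k$, and all nodes lie in $\{|q|\leq\kappa\}$.

\begin{prop}\label{prop:flat}
For small $\kappa$, one can choose the data $(\mathbf c,h_0)$, the signs and the sets $\Omega_k$ so that the following holds for each $k\geq0$. The system $G^k$ that equals $G[\Omega_i]$ on $S_i$ for $i\leq k$, and $\Gb_i[\bar h_i]$ for $i>k$, is admissible. Its reduced energy $F_k$ satisfies
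\begin{equation}\label{flat}
|\partial_\theta^\beta F_k(q)|\leq\rho_k^{100}\qquad\text{for all }|\beta|<m\text{ and all nodes }q\text{ of level }k.
\end{equation}
\end{prop}

The main tool is a family of densities that adjust the jet at one point and have almost no effect at the others.

\begin{lem}\label{lem:bump}
Let $k\geq1$ and $\rho=\rho_k$. Let $G$ be admissible of depth $k-1$, with fixed point $\Gamma(q)$, and let $q^*=(\theta^*,\mu^*)$ satisfy $|q^*|\leq\kappa$. There are even functions $h_\alpha$, $|\alpha|<m$, supported in $S_k'$, with the following properties.
\begin{itemize}
\item[(i)] $\|h_\alpha\|_{C^l}\leq\rho^{-3-l}$ for $l\leq M+1$.
\item[(ii)] $\rho^{|\beta|}\partial_\theta^\beta\,\Gb_k[h_\alpha](\Gamma(q))\big|_{q=q^*}=\delta_{\alpha\beta}+o(1)$ for $|\beta|<m$.
\item[(iii)] Let $\widetilde\Gamma(q)$ be the fixed point of an admissible system that differs from $G$ only on $S_k$. If $|q|\leq2\kappa$ and $|\theta-\theta^*|\geq\max(\rho^{0.95}/4,|\mu-\mu^*|)$, then
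$$
|\Gb_k[h_\alpha](\widetilde\Gamma(q))|\leq\rho^{M/21}.
$$
\end{itemize}
\end{lem}

\begin{proof}
Let $N^*(z)$ and $\xi(z)$ be the values of $N$ and $\nabla_\theta N$ for the field $\Gamma(q)$ at $q=q^*$. By \eqref{N0} and Proposition \ref{prop:red}(i),
$$
(N^*,\xi)=(z_0,z')+o(1)\quad\text{in }C^{2M}(S_k).
$$
So there is a ball of radius $c4^{-k}$ in $S_k'$, centered at a zero $z^*$ of $N^*$, on which $(N^*,\xi)$ are coordinates.

Fix a nonzero $0\leq\Psi\in C_c^\infty((1,2))$ and put $\psi=\Psi^{(M)}$. As $p'$ is not an integer, the numbers $b_l=\int\psi(t)\,\partial_t^l(t^{p'})\,dt$ are all nonzero. By translating and scaling a fixed family dual to the monomials, we find functions $\chi_\alpha$, supported in a sufficiently small ball of radius $c'4^{-k}$ about $\xi(z^*)$, such that
$$
b_{|\beta|}\int\chi_\alpha(\xi)\,\xi^\beta\,d\xi=\delta_{\alpha\beta}\quad(|\beta|<m),\qquad\|\chi_\alpha\|_{C^{M+1}}\leq C_k.
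$$
In the coordinate ball, define
$$
h_\alpha=-\rho^{-1-p'}\psi(N^*/\rho)\,\chi_\alpha(\xi)\,|\det D_z(N^*,\xi)|,
$$
and set $h_\alpha=0$ elsewhere. Then (i) holds. At the end we replace $h_\alpha$ by its even part. This does not affect (ii) or (iii), because all fixed points are symmetric.

To prove (ii), consider $H(v)=\Gb_k[h_\alpha](\Gamma(\theta^*+\rho v,\mu^*))$ for $|v|\leq1$. For this field, $N=N^*+\rho v\cdot\xi+O(\rho^2)$. Lemma \ref{lem:law}(iii) and a change of variables give
$$
H(v)=\iint\psi(t)\chi_\alpha(\xi)\,|t+v\cdot\xi|^{p'}\,dtd\xi+O(C_k\rho).
$$
The integral is smooth for $|v|\leq1$, and its derivative of order $\beta$ at $v=0$ is $\delta_{\alpha\beta}$. Lemma \ref{lem:avg} and Proposition \ref{prop:red}(ii) give $\|H\|_{C^{M-1}}\leq C\rho^{-3}$. By \eqref{interp}, the error term is therefore $O(C_k\rho^{0.9})$ in $C^m$ near $v=0$.

For (iii), let $\widetilde N$ belong to $\widetilde\Gamma(q)$ and put $\delta=|\theta-\theta^*|$. By Proposition \ref{prop:red}(i) and (iii),
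$$
\frac{\widetilde N-N^*}\delta=\frac{\theta-\theta^*}\delta\cdot z'+o(1),\qquad\widetilde N=z_0+o(1)\qquad\text{in }C^{2M}(S_k).
$$
The gradients of these two functions are uniformly independent. Hence there is a vector field $Y$, bounded in $C^M(S_k)$, with $Y\widetilde N=0$ and $YN^*=\delta$. It follows that
$$
\psi(N^*/\rho)=(\rho/\delta)^M\,Y^M\big(\Psi(N^*/\rho)\big).
$$
Integrate by parts $M$ times. The derivatives of $g_k(\widetilde\Gamma(q)(z,\cdot))$ along $Y$ are bounded, by Lemma \ref{lem:law}(ii). We obtain the bound $C_k\rho^{-3}(\rho/\delta)^M\leq C_k\rho^{M/20-3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
\noindent{\bf Step 1: The root.}
Consider the system of depth $0$ with $G_{S_0}=\Gb_0[h_0]$. The jet of its reduced energy at $q=0$ depends continuously on the data. By Proposition \ref{prop:red}(i), it is uniformly close to the jet of $F^0$. By Lemma \ref{lem:simplex} and Brouwer's theorem, it vanishes for some data, which we fix.

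Choose $\Omega_0$ by Lemma \ref{lem:real}. Apply Proposition \ref{prop:red}(iv) along the segment from $\Gb_0[h_0]$ to $G[\Omega_0]$. This shows that the reduced energy changes by at most $\tau_0^M$. Now \eqref{interp} and Proposition \ref{prop:red}(ii) give \eqref{flat} for $k=0$.

For the remaining steps, let $k\geq1$ and $\rho=\rho_k$, and assume that $G^{k-1}$ has been constructed.

\noindent{\bf Step 2: One child at a time.}
We label the children of all nodes of level $k-1$ by $i$. Child $i$ has a parent $P=(\theta_P,\mu_P)$, a position $\theta_i$ and an offset $\nu_i$. None of these depends on the sign $\epsilon_P$, which is still to be chosen. By Taylor's formula at $\theta_P$, the induction hypothesis and Proposition \ref{prop:red}(ii),
\begin{equation}\label{taylor}
\rho^{|\beta|}|\partial_\theta^\beta F_{k-1}(\theta_i,\mu_P)|\leq C\rho_{k-1}^{100}+C\rho_{k-1}^{-m}\rho^{0.85m}\leq C\rho^{80},\qquad|\beta|<m.
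\end{equation}

Let $h_{i,\alpha}$ be given by Lemma \ref{lem:bump} for $G^{k-1}$ and $q^*=(\theta_i,\mu_P)$. For a vector $y=(y_\alpha)$ with $|y|\leq\rho^{20}$, write $y\cdot h_i=\sum_\alpha y_\alpha h_{i,\alpha}$. Replace $\bar h_k$ by $\bar h_k+y\cdot h_i$ in $G^{k-1}$. By Lemma \ref{lem:avg}, the new system is admissible of depth $k$. Let $F^{i,y}$ be its reduced energy, and put
$$
\mathcal Z(y,\nu)=\big(\rho^{|\beta|}\partial_\theta^\beta F^{i,y}(\theta_i,\mu_P+\nu)\big)_{|\beta|<m}.
$$

Proposition \ref{prop:red}(ii) remains valid with $\rho^{-5}y$ as an additional variable. Indeed, the derivatives of $\Phi$ of total order $l$ that involve this variable are bounded by $C_k\rho^{2-l}\leq\rho^{1-l}$. Together with \eqref{taylor}, Proposition \ref{prop:red}(iv) and Lemma \ref{lem:bump}(ii), this gives
$$
|\mathcal Z(0,0)|\leq C\rho^{80},\quad D_y\mathcal Z(0,0)=\mathrm{Id}+o(1),\quad|\partial_\nu\mathcal Z|\leq C,\quad|D^2\mathcal Z|\leq C\rho^{-11}.
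$$
By the contraction principle, for $|\nu|\leq\rho^{32}$ the equation $\mathcal Z(y,\nu)=0$ has a solution
\begin{equation}\label{yi}
y_i(\nu)=\nu y_i'+O(\rho^{53}),\qquad|y_i'|\leq C,
\end{equation}
where $y_i'=-D_y\mathcal Z(0,0)^{-1}\partial_\nu\mathcal Z(0,0)$ does not depend on $\nu$.

\noindent{\bf Step 3: Choosing the signs.}
We claim that the signs can be chosen so that the total correction $h=\sum_iy_i(\epsilon_P\nu_i)\cdot h_i$ satisfies
\begin{equation}\label{hbound}
\|h\|_{C^l}\leq\rho^{4-l},\qquad0\leq l\leq M.
\end{equation}
There are at most $2^k\rho^{-40}$ children. So the error terms in \eqref{yi} contribute at most $C_k\rho^{10}$ to $\rho^l|D^lh|$. The remaining part of $h$ is $\sum_P\epsilon_PH_P$, where
$$
H_P=\sum_{i\text{ child of }P}\nu_i\,y_i'\cdot h_i,\qquad\rho^l|D^lH_P|\leq C\rho^{-8+32-3}=C\rho^{21}\quad(l\leq M+1).
$$
There are at most $2^k\rho^{-32}$ parents.

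Let the $\epsilon_P$ be independent uniform random signs. Hoeffding's inequality states that $\mathbb P(|\sum\epsilon_Pb_P|>t)\leq2\exp(-t^2/(2\sum b_P^2))$ for real numbers $b_P$. Hence, for each $z$ and $|\beta|\leq M$,
$$
\mathbb P\Big(\rho^{|\beta|}\Big|\sum_P\epsilon_P\partial_z^\beta H_P(z)\Big|>\rho^{9/2}\Big)\leq2\exp\Big(-\frac1{C_k\rho}\Big).
$$
A $\rho^{20}$-net of $S_k$ can be chosen with at most $C\rho^{-20n}$ points. So for some choice of signs, none of these events occurs at any point of the net. Moving from the net to an arbitrary point adds at most $C_k\rho^{-32}\rho^{21-1}\rho^{20}=C_k\rho^8$. This proves \eqref{hbound}, and it fixes the nodes $(\theta_i,\mu_i)$ of level $k$.

\noindent{\bf Step 4: All children at once.}
The function $h$ is even and supported in $S_k'$. By \eqref{hbound}, $0\leq\bar h_k+h\leq2\rho^4$. Choose $\Omega_k$ for this density by Lemma \ref{lem:real}. By \eqref{hbound} and Lemma \ref{lem:avg}, the system $G^k$ is admissible.

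Fix a child $i$, and write $y=y_i(\epsilon_P\nu_i)$. Let $q=(\theta,\mu_i)$ with $|\theta-\theta_i|\leq\rho$. Consider another child $j$, and let $l-1$ be the level of the last common ancestor of $i$ and $j$. By \eqref{list}, $|\theta-\theta_j|\geq\rho_l^{0.95}/4$. Moreover, $\mu_i$ differs by at most $2\rho_l^{32}$ from the $\mu$-coordinate of the parent of $j$. Therefore Lemma \ref{lem:bump}(iii) applies to the functions $h_{j,\alpha}$ at $q$.

Join the system that defines $F^{i,y}$ to $G^k$ by a segment, all of whose points are admissible. The two endpoints differ by the corrections for the other children and by the error in Lemma \ref{lem:real}. Proposition \ref{prop:red}(iv) gives
$$
|F_k(q)-F^{i,y}(q)|\leq C_k\rho^{-40}\rho^{32}\rho^{M/21}+\tau_k^M\leq\rho^{4m}.
$$
By \eqref{interp} on the ball $|\theta-\theta_i|\leq\rho$ and Proposition \ref{prop:red}(ii), the jet of this difference at $(\theta_i,\mu_i)$ is $O(\rho^{2m})$. The jet of $F^{i,y}$ vanishes there by Step 2. This proves \eqref{flat} and completes the induction.
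\end{proof}

\section{The spectrum and the large time limit}\label{sec:end}
It remains to let $k\to\infty$ and to choose the lists in \eqref{list}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{cantor}]
Fix a small $\kappa$ and apply Proposition \ref{prop:flat}. Let $\Omega$ be the union of the main balls and all the sets $\Omega_k$. It is a bounded union of countably many open balls with disjoint closures. The system with $G_{S_k}=G[\Omega_k]$ for all $k$ is admissible. Let $F$ be its reduced energy.

By Proposition \ref{prop:red}(iii), the fixed points of $G^k$ converge uniformly to the fixed point of this system. By \eqref{F} and Proposition \ref{prop:red}(iv), it follows that $F_k\to F$ in $C^1$. The nodes along any infinite branch converge to a point $q=(\theta,\mu)$, and \eqref{flat} gives $F(q)=0$ and $\nabla_\theta F(q)=0$. By Lemma \ref{lem:eig}, the number $\lambda_1R^{-\sigma}+\kappa\mu$ is in the spectrum of $\Omega$.

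Suppose that $n\geq100$. A ball of radius $\rho_k^{0.85}$ in $\R^d$ contains at least $c\rho_k^{-d/10}\geq c\rho_k^{-9.9}$ points that are $\rho_k^{0.95}$-separated. We may therefore take lists of length $\lceil\rho_k^{-8}\rceil$. Choose the $\nu_j$ equally spaced, so that the intervals $[\nu_j-\rho_k^{40},\nu_j+\rho_k^{40}]$ cover $[-\rho_k^{32},\rho_k^{32}]$. Whatever the signs are, the interval of each node is then covered by the intervals of its children. Hence every $\mu$ with $|\mu|\leq\kappa^{40}$ is the limit along some branch. The spectrum of $\Omega$ thus contains
$$
\big[\lambda_1R^{-\sigma}-\kappa^{41},\ \lambda_1R^{-\sigma}+\kappa^{41}\big].
$$

For any $n\geq2$, we may take lists of length two with $\nu_j=\pm\rho_k^{32}/2$. The two children of each node then have disjoint intervals, and the limits along the branches form a Cantor set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rates}]
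Let $\lambda$ belong to the interval just found, let $u$ be a corresponding eigenfunction, and put $\varrho=\lambda^{1/(p-1)}$. Then $v(x,t)=e^{-\varrho t}u(x)$ is bounded in $W_0^{s,p}(\Omega)$, its time derivative lies in $L^p(\Omega\times(0,\infty))$, and
$$
\J(v_t)=-\lambda\J(v)=-\laps v.
$$
So $v$ is a weak solution of \eqref{flow} in the sense of \cite{HL16}, and $e^{\varrho t}v(\cdot,t)=u$ for all $t$.
\end{proof}

\end{document}
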